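\documentclass{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\En}{\mathsf{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\oX}{\overline{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Boundary complexes of affine varieties]{Fundamental groups of boundary complexes of affine varieties}
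\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Payne asked which homotopy types occur as boundary complexes of affine varieties. We show that in dimension at least three, the fundamental group of such a complex has Kazhdan's property~(T), and that an amenable group occurs if and only if it is finite. In odd characteristic, we construct a smooth affine threefold for which this group is infinite.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{pay}, Payne attached to every irreducible complex variety $X$ a simple homotopy type $\Delta(X)$, called its \emph{boundary complex}. It is represented by the dual complex of the divisor at infinity in a normal crossings compactification of a resolution of $X$. (The definitions are recalled in Section~\ref{sec:background}.) If $X$ is affine of dimension $n$, then
\begin{equation}\label{eqn:rational}
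\tilde H^k(\Delta(X),\Q) = 0 \qquad\text{for $k \le n-2$};
\end{equation}
see~\cite{hac, pay}. Nevertheless, $\Delta(X)$ need not be a wedge of spheres: an example of Koll\'ar~\cite[\S2]{pay} shows that it can be a real projective space. Payne asked which simple homotopy types arise from affine varieties~\cite[\S1]{pay}.

He asked the same question for resolution complexes of rational singularities, which satisfy a similar vanishing theorem. In that setting, Kapovich and Koll\'ar~\cite{kk} showed that the possible fundamental groups are the finitely presented groups $G$ with $H_1(G,\Q) = H_2(G,\Q) = 0$.

In this paper, we study the fundamental group in the affine case, and we find that it is much more constrained.

\begin{thm}\label{thm:main}
Let $n \ge 3$. Let $X$ be an irreducible complex affine variety of dimension $n$, with arbitrary singularities, and let $\Gamma = \pi_1(\Delta(X))$.
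\begin{enumerate}
\item For every local system of Hilbert spaces $\cH$ on $\Delta(X)$, we have\label{it:main-vanish}
\[
H^k(\Delta(X),\cH) = 0 \qquad\text{for $1 \le k \le n-2$.}
\]
In particular, $\Gamma$ has Kazhdan's property~\textup{(T)}.
\item Every isometric action of $\Gamma$ on a Hadamard manifold has a fixed point.\label{it:main-fixed}
\end{enumerate}
Moreover, an amenable group is the fundamental group of the boundary complex of an $n$-dimensional affine variety if and only if it is finite. In that case, the variety can be chosen to be smooth.
\end{thm}

For threefolds, this answers Payne's question for complexes with amenable fundamental group, up to homotopy and the addition of $2$-spheres (Corollary~\ref{cor:threefold}). It does not answer the whole question. We do not classify the higher homotopy types, and we do not know whether $\Gamma$ can be infinite over $\C$.

Parts~\eqref{it:main-vanish} and~\eqref{it:main-fixed} also hold for the dual complex of an ample divisor with simple normal crossings support in positive characteristic. There, the group need not be finite.

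\begin{thm}\label{thm:charp}
Let $p$ be an odd prime. There is a smooth projective threefold over $\overline{\F}_p$ containing an effective ample divisor with simple normal crossings support whose dual complex has infinite fundamental group.
\end{thm}

When $X$ is smooth and complex, the Lefschetz hyperplane theorem exhibits $\Gamma$ as a quotient of the fundamental group of a smooth compactification; see~\cite[\S4.2]{em}. Its finiteness is then a special case of a question of Nori~\cite{nor}, and its finite-dimensional representations can be studied with harmonic maps on the compactification, as in the work of Lasell--Ramachandran~\cite{lr}. When $X$ is singular, local systems on $\Delta(X)$ need not extend to the compactification. Our argument takes place entirely on the boundary.

The proof uses an anticommutation relation between restriction and push-forward maps. Combined with the Hodge index theorem on each stratum, this relation gives a sharp spectral gap for a weighted Laplacian on $\Delta(X)$. The passage from local inequalities to global vanishing is Garland's method~\cite{gar}, which was applied to property~(T) in~\cite{bs, zuk} and to nonlinear actions in~\cite{wan, in}. For related uses of local Hodge index inequalities, see~\cite{rz} and~\cite{svh}.

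\subsection*{Contents}
Section~\ref{sec:background} recalls boundary complexes and introduces the positivity condition that we need. The anticommutation relation is proved in Section~\ref{sec:chow}. It is applied to Hilbert spaces in Section~\ref{sec:vanishing}, and the argument is adapted to Hadamard manifolds in Section~\ref{sec:hadamard}. Section~\ref{sec:finite} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:charp} contains the proof of Theorem~\ref{thm:charp}. We end with some examples in Section~\ref{sec:examples}.

\section{Background on boundary complexes}
\label{sec:background}

\subsection{Strata and dual complexes}
\label{ss:strata}

Let $\bk$ be an algebraically closed field, and let $Y$ be a smooth connected projective variety of dimension $n$ over $\bk$. Let
\[
D = D_1 \cup \cdots \cup D_N \subset Y
\]
be a divisor with simple normal crossings. For $I \subset \{1,\ldots,N\}$, put $D_I = \bigcap_{i \in I} D_i$. A \emph{stratum} is a connected component $Z$ of some $D_I$ with $I \ne \varnothing$. The set $I$ is determined by $Z$, and is denoted by $I_Z$. Let $\cS_r$ be the set of strata of codimension $r$ in $Y$.

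If $Z$ is a stratum and $\varnothing \ne J \subset I_Z$, there is a unique stratum $W \supset Z$ with $I_W = J$. We write $Z \prec W$ if $Z$ is a divisor in $W$. In that case $I_Z = I_W \cup \{i\}$ for some $i = i(Z,W)$, and we set
\[
[Z:W] = (-1)^{|\{ j \in I_W \mid j < i\}|}.
\]

The \emph{dual complex} $\Delta(D)$ has one $(r-1)$-simplex for each $Z \in \cS_r$. The faces of this simplex correspond to the strata that contain $Z$.

\subsection{Boundary complexes}

Let $X$ be an irreducible complex variety. Choose a proper birational map $\tilde X \to X$ with $\tilde X$ smooth, and a smooth compactification $Y$ of $\tilde X$ such that $D = Y \smallsetminus \tilde X$ has simple normal crossings. By~\cite[Theorem~1.1]{pay}, the simple homotopy type of $\Delta(D)$ depends only on $X$. This is the boundary complex $\Delta(X)$.

\subsection{Positive divisors}

If $X$ is affine but has nonisolated singularities, $D$ need not support an ample divisor. The following weaker condition is enough for our purposes.

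\begin{defn}\label{defn:positive}
The divisor $D$ is \emph{positive} if it is connected and nonempty, and if there are positive integers $a_1, \ldots, a_N$ and a linear equivalence
\[
B := \sum_{i=1}^N a_i D_i \sim A + E,
\]
where $A$ is ample, and $E$ is an effective divisor (possibly zero) whose support contains no stratum of $D$.
\end{defn}

For instance, if $n \ge 2$ and $D$ is the support of an effective ample divisor, then $D$ is positive. In the setting of Definition~\ref{defn:positive}, $E$ restricts to an effective divisor on every stratum $Z$. It follows that
\begin{equation}\label{eqn:positive}
(B \cdot A^{\dim Z - 1} \cdot Z) \ge (A^{\dim Z} \cdot Z) \qquad\text{whenever $\dim Z \ge 1$.}
\end{equation}

\begin{lem}\label{lem:positive}
Let $X$ be an irreducible complex affine variety of dimension $n \ge 2$. Then $\Delta(X)$ is represented by the dual complex of a positive divisor.
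\end{lem}
\begin{proof}
Normalizing $X$ does not change $\Delta(X)$, so we may assume that $X$ is normal. Embed $X$ as a closed subvariety of an affine space, and let $\oX$ be the normalization of its projective closure. Then $\oX \smallsetminus X$ is the support of an effective ample Cartier divisor $H$. Let $T$ be the union of this support and the singular locus of $\oX$.

By Hironaka's theorem, there is a composition $\phi: Y \to \oX$ of blow-ups with centers lying over $T$ such that $Y$ is smooth and $\phi^{-1}(T)$ is a divisor with simple normal crossings. Let $D$ be the support of $\phi^*H$. Then $\Delta(D)$ represents $\Delta(X)$. The divisor $D$ is connected, because $H$ is connected and $\phi$ has connected fibers.

Since $\phi$ is a composition of blow-ups, there is an effective divisor $F$ supported on $\phi^{-1}(T)$ such that $-F$ is $\phi$-ample. Write $F = F' + E$, where $F'$ is supported on $D$, and $E$ has no component in $D$. For $m \gg 0$, the divisor $A = m\phi^*H - F$ is ample, and $B = m\phi^*H - F'$ has a positive coefficient on every $D_i$. We have $B = A + E$. The support of $E$ contains no stratum of $D$, because $\phi^{-1}(T)$ has simple normal crossings.
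\end{proof}

In Sections~\ref{sec:chow}--\ref{sec:hadamard}, we fix a positive divisor $D \subset Y$ over an arbitrary algebraically closed field, together with data as in Definition~\ref{defn:positive}. For a stratum $Z$, put
\begin{equation}\label{eqn:weights}
a_Z = \prod_{i \in I_Z} a_i
\qquad\text{and}\qquad
m(Z) = a_Z\, (A^{\dim Z} \cdot Z) > 0.
\end{equation}

\section{Direct sums of Chow groups}
\label{sec:chow}

A \emph{local system of Hilbert spaces} $\cH$ on $\Delta(D)$ is a local system arising from an orthogonal representation of $\pi_1(\Delta(D))$ on a real Hilbert space, of any dimension. Unitary representations are included by forgetting the complex structure.

Let $\cH_Z$ be the space of sections of $\cH$ over the closed simplex corresponding to $Z$. If $Z \subset W$, restriction gives an isometric isomorphism $\cH_Z \cong \cH_W$. These isomorphisms are transitive, and we omit them from the notation.

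\subsection{Restriction and push-forward}

For $r \ge 1$ and $s \ge 0$, let
\[
K^{r,s} = \bigoplus_{Z \in \cS_r} \CH^s(Z) \otimes_\Z \cH_Z.
\]
The tensor product is not completed. Define $\epsilon: K^{r,s} \to K^{r+1,s}$ and, for $r \ge 2$, $\eta: K^{r,s} \to K^{r-1,s+1}$ by
\[
(\epsilon x)_Z = \sum_{W \succ Z} [Z:W]\, x_W|_Z,
\qquad
(\eta x)_W = \sum_{Z \prec W} [Z:W]\, a_{i(Z,W)}\, (Z \hookrightarrow W)_* x_Z.
\]
Observe that $(K^{\bullet+1,0}, \epsilon)$ is the cellular cochain complex of $\Delta(D)$ with coefficients in $\cH$.

\begin{lem}\label{lem:anticommute}
For $r \ge 2$ and $x \in K^{r,s}$, we have $(\epsilon\eta + \eta\epsilon)x = B \cdot x$.
\end{lem}
\begin{proof}
We may assume that $x$ is supported on a single stratum $Z$. Each term of $\epsilon\eta x$ or $\eta\epsilon x$ is obtained by deleting one index $i$ and inserting one index $j$, in some order.

We first treat the terms with $i = j$. In $\epsilon\eta x$, we have $i \in I_Z$. We push $x$ forward to the stratum $W \succ Z$ with $i(Z,W) = i$, and then restrict to the components of $W \cap D_i$. The components other than $Z$ are disjoint from $Z$. By the self-intersection formula, the result is $a_i D_i \cdot x$. In $\eta\epsilon x$, we have $i \notin I_Z$. We restrict $x$ to the components of $Z \cap D_i$ and push forward to $Z$, and the result is again $a_i D_i \cdot x$. The sum of all these terms is $B \cdot x$.

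Now fix $i \in I_Z$ and $j \notin I_Z$, and let $W$ be as above. For each component $V$ of $Z \cap D_j$, let $Z' \supset V$ be the stratum with $I_{Z'} = I_W \cup \{j\}$. It is a component of $W \cap D_j$. The contribution of $V$ to $\eta\epsilon x$ is
\[
[V:Z][V:Z']\, a_i\, (V \hookrightarrow Z')_*(x|_V).
\]
On the other hand, $Z$ meets $W \cap D_j$ transversally in $W$. By base change, the part of $\epsilon\eta x$ belonging to $(i,j)$ is the sum, over the same strata $V$, of
\[
[Z:W][Z':W]\, a_i\, (V \hookrightarrow Z')_*(x|_V).
\]
The two identifications of $\cH_Z$ with $\cH_{Z'}$ agree, because the simplices of $Z$, $Z'$, and $W$ are all faces of the simplex of $V$. Finally, $[V:Z][V:Z'] = -[Z:W][Z':W]$, so these terms cancel.
\end{proof}

\begin{rmk}
For the special fiber of a semistable family, $B$ is trivial, and Lemma~\ref{lem:anticommute} becomes a familiar relation in the weight spectral sequence~\cite{rz, gn}. An equivariant sheaf-theoretic form, with a nonzero right-hand side, is given by Achar and Rider in~\cite[Lemma~4.1]{ar}.
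\end{rmk}

\subsection{An intersection pairing}

Let $x \in K^{r,s}$ and $y \in K^{r,t}$, where $r + s + t \le n$. We set
\[
\la x, y\ra = \sum_{Z \in \cS_r} a_Z \deg(x_Z \cdot y_Z \cdot A^{n-r-s-t}).
\]
Here $x_Z \cdot y_Z$ is formed using the intersection product on $Z$ and the inner product on $\cH_Z$. This pairing is symmetric.

\begin{lem}\label{lem:adjoint}
Let $x \in K^{r,s}$ and $y \in K^{r+1,t}$, where $r+s+t+1 \le n$. Then $\la \epsilon x, y\ra = \la x, \eta y\ra$.
\end{lem}
\begin{proof}
For $Z \prec W$, we have $a_Z = a_W a_{i(Z,W)}$. The claim is then the projection formula for $Z \hookrightarrow W$, summed over all such pairs.
\end{proof}

\begin{lem}\label{lem:hodge}
Let $W$ be a stratum of dimension $e \ge 2$, let $U$ be a real inner product space, and let $\beta \in \CH^1(W) \otimes U$. Then
\[
\deg(\beta \cdot \beta \cdot A^{e-2}) \le \frac{\|\deg(\beta \cdot A^{e-1})\|^2}{(A^e \cdot W)}.
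\]
\end{lem}
\begin{proof}
Write $\beta$ as a finite sum $\sum_l \beta_l \otimes u_l$, where the $u_l$ are orthonormal and the $\beta_l$ are real divisor classes. The Hodge index theorem, which holds in every characteristic, states that on $W$,
\[
(\beta_l^2 \cdot A^{e-2})(A^e) \le (\beta_l \cdot A^{e-1})^2.
\]
Now sum over $l$.
\end{proof}

\section{The vanishing theorem}
\label{sec:vanishing}

For $k \ge 0$, write $C^k = K^{k+1,0}$, and write $d$ for the coboundary map $\epsilon: C^k \to C^{k+1}$. The pairing of Section~\ref{sec:chow} makes $C^k$ into a Hilbert space, with
\[
\|\alpha\|^2 = \sum_{Z \in \cS_{k+1}} m(Z) \|\alpha_Z\|^2.
\]
Let $k \ge 1$. By Lemma~\ref{lem:adjoint}, the adjoint $d^*: C^k \to C^{k-1}$ is given by
\begin{equation}\label{eqn:dstar}
(d^*\alpha)_W = \frac{\deg((\eta\alpha)_W \cdot A^{n-k-1})}{(A^{n-k} \cdot W)}
\qquad\text{for $W \in \cS_k$.}
\end{equation}

\begin{prop}\label{prop:gap}
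Let $1 \le k \le n-2$. If $\alpha \in C^k$ satisfies $d\alpha = 0$, then
\[
\|d^*\alpha\| \ge \|\alpha\|.
\]
\end{prop}
\begin{proof}
Let $\beta = \eta\alpha \in K^{k,1}$. Since $k + 2 \le n$, the number $\la \beta,\beta\ra$ is defined. We will bound it from both sides.

By Lemma~\ref{lem:anticommute}, we have $\epsilon\beta = B \cdot \alpha$. Lemma~\ref{lem:adjoint} and~\eqref{eqn:positive} then give
\[
\la \beta,\beta\ra = \la \epsilon\beta, \alpha\ra
= \sum_{Z \in \cS_{k+1}} a_Z\, (B \cdot A^{n-k-2} \cdot Z)\, \|\alpha_Z\|^2
\ge \|\alpha\|^2.
\]
On the other hand, each $W \in \cS_k$ has dimension $n - k \ge 2$. By Lemma~\ref{lem:hodge} and~\eqref{eqn:dstar},
\[
\la \beta,\beta\ra \le \sum_{W \in \cS_k} a_W \frac{\|\deg(\beta_W \cdot A^{n-k-1})\|^2}{(A^{n-k} \cdot W)} = \|d^*\alpha\|^2.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:vanishing}
Let $D$ be a positive divisor. For every local system of Hilbert spaces $\cH$, we have $H^k(\Delta(D),\cH) = 0$ for $1 \le k \le n-2$. If $n \ge 3$, then $\pi_1(\Delta(D))$ has property~\textup{(T)}.
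\end{thm}
\begin{proof}
The $k$-cocycles form a closed subspace $\ker d \subset C^k$. Regard $d$ as a bounded operator $C^{k-1} \to \ker d$. Its adjoint is the restriction of $d^*$, which is bounded below by Proposition~\ref{prop:gap}. An operator between Hilbert spaces whose adjoint is bounded below is surjective. This proves the first assertion.

Let $\Gamma = \pi_1(\Delta(D))$, and assume that $n \ge 3$. For every orthogonal representation $\cH$ of $\Gamma$, we have $H^1(\Gamma,\cH) = H^1(\Delta(D),\cH) = 0$. For a countable group, this condition is equivalent to property~(T), by the Delorme--Guichardet theorem~\cite[Theorem~2.12.4]{bhv}.
\end{proof}

\section{Actions on Hadamard manifolds}
\label{sec:hadamard}

Assume that $n \ge 3$. Let $\Gamma = \pi_1(\Delta(D))$ act by isometries on a \emph{Hadamard manifold} $M$, that is, a complete simply connected Riemannian manifold of nonpositive sectional curvature. Following the approach of~\cite{wan, in}, we will prove a nonlinear version of the case $k = 1$ of Proposition~\ref{prop:gap}.

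Let $\tilde\Delta$ be the universal cover of $\Delta(D)$. For each $i$, choose a vertex $x_i \in \tilde\Delta$ over the vertex corresponding to $D_i$. A $\Gamma$-equivariant map $f$ from the vertices of $\tilde\Delta$ to $M$ is the same as a point $(f(x_1), \ldots, f(x_N)) \in M^N$. We give $M^N$ the complete Riemannian metric in which the metric tensor of the $i$th factor is multiplied by $m(D_i)$.

Each $Z \in \cS_2$ corresponds to an edge of $\Delta(D)$. Let $\ell_Z$ be the distance between the values of $f$ at the two ends of a lift of this edge. The \emph{energy}
\[
\En(f) = \sum_{Z \in \cS_2} m(Z)\, \ell_Z^2
\]
is a smooth function on $M^N$.

\begin{lem}\label{lem:gradient}
We have $\|\nabla\En\|^2 \ge 4\En$ everywhere on $M^N$.
\end{lem}
\begin{proof}
Fix $f$, and let $U_i$ be the tangent space to $M$ at $f(x_i)$. For $Z \prec D_i$, lift the edge of $Z$ so that it starts at $x_i$, let $y$ be its other end, and put
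\[
u_{i,Z} = \exp_{f(x_i)}^{-1} f(y) \in U_i.
\]
Then $\|u_{i,Z}\| = \ell_Z$. By the first variation formula, $\nabla\En = -2(v_1, \ldots, v_N)$, where
\[
v_i = \frac{1}{m(D_i)} \sum_{Z \prec D_i} m(Z)\, u_{i,Z}.
\]
Consider the classes
\[
\beta_i = \sum_{Z \prec D_i} a_{i(Z,D_i)}\, [Z] \otimes u_{i,Z} \in \CH^1(D_i) \otimes U_i.
\]
We have $\deg(\beta_i \cdot A^{n-2}) = (A^{n-1} \cdot D_i)\, v_i$, so Lemma~\ref{lem:hodge} gives
\begin{equation}\label{eqn:upper}
\sum_{i=1}^N a_i \deg(\beta_i \cdot \beta_i \cdot A^{n-3}) \le \sum_{i=1}^N m(D_i)\|v_i\|^2 = \tfrac14 \|\nabla\En\|^2.
\end{equation}

Expand the left-hand side as a sum over $i$ and ordered pairs $Z, Z' \prec D_i$. If $I_Z = \{i,j\}$, then the terms with $Z' = Z$, coming from $D_i$ and from $D_j$, add up to
\begin{equation}\label{eqn:diagonal}
a_Z\, ((a_iD_i + a_jD_j) \cdot A^{n-3} \cdot Z)\, \ell_Z^2.
\end{equation}

If $Z' \ne Z$, then $Z$ and $Z'$ are either disjoint or meet transversally in $D_i$ along strata $V \in \cS_3$. Such a $V$ corresponds to a triangle with sides $Z$, $Z'$, and $Z''$. The pairs $(Z,Z')$ and $(Z',Z)$ contribute $2m(V)\la u_{i,Z}, u_{i,Z'}\ra$ at its $i$th corner. The exponential map of a Hadamard manifold does not decrease distances, so $\|u_{i,Z} - u_{i,Z'}\| \le \ell_{Z''}$. Therefore,
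\[
2\la u_{i,Z}, u_{i,Z'}\ra \ge \ell_Z^2 + \ell_{Z'}^2 - \ell_{Z''}^2.
\]
Adding over the three corners, we see that the total contribution of $V$ is at least
\begin{equation}\label{eqn:offdiagonal}
m(V)(\ell_Z^2 + \ell_{Z'}^2 + \ell_{Z''}^2).
\end{equation}

For fixed $Z$, we have $\sum_{V \prec Z} m(V) = a_Z \sum_{l \notin I_Z} a_l (D_l \cdot A^{n-3} \cdot Z)$. Combining this with~\eqref{eqn:diagonal} and~\eqref{eqn:offdiagonal}, we find that the left-hand side of~\eqref{eqn:upper} is at least
\[
\sum_{Z \in \cS_2} a_Z\, (B \cdot A^{n-3} \cdot Z)\, \ell_Z^2.
\]
By~\eqref{eqn:positive}, this is at least $\En(f)$.
\end{proof}

\begin{thm}\label{thm:fixed}
Let $D$ be a positive divisor, and assume that $n \ge 3$. Every isometric action of $\Gamma = \pi_1(\Delta(D))$ on a Hadamard manifold has a fixed point. In particular, every homomorphism $\Gamma \to \GL_m(\C)$ has relatively compact image.
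\end{thm}
\begin{proof}
Choose a point $f_0 \in M^N$. The function
\[
f \mapsto \sqrt{\En(f)} + \tfrac12 \operatorname{dist}(f,f_0)
\]
is continuous, nonnegative, and proper, so it attains its minimum at some point $f$. Suppose that $\En(f) > 0$. By Lemma~\ref{lem:gradient}, the gradient of $\sqrt{\En}$ at $f$ has norm at least $1$. Moving a short distance in the opposite direction then decreases our function, a contradiction.

Thus $\En(f) = 0$. Since $\tilde\Delta$ is connected, $f$ is constant, and its value is fixed by $\Gamma$. The last assertion follows by taking $M = \GL_m(\C)/\mathrm{U}(m)$.
\end{proof}

\section{Finite fundamental groups}
\label{sec:finite}

In this section, we work over $\C$. The following construction is an algebraic version of Milnor's join model for a classifying space.

\begin{prop}\label{prop:finite}
Let $G$ be a finite group, and let $n \ge 3$. There is a smooth affine variety $X$ of dimension $n$ such that $\pi_1(\Delta(X)) \cong G$ and such that the universal cover of $\Delta(X)$ is $(n-2)$-connected.
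\end{prop}
\begin{proof}
The group $G$ is a quotient of a surface group, so it acts freely on some smooth connected projective curve $C$. Choose nonempty finite $G$-stable subsets $\Sigma_1, \ldots, \Sigma_n \subset C$, and let
\[
D' = \bigcup_{i=1}^n \mathrm{pr}_i^{-1}(\Sigma_i) \subset C^n.
\]
This is an ample divisor with simple normal crossings. Its dual complex is the join $\Sigma_1 * \cdots * \Sigma_n$, which is $(n-2)$-connected.

Let $G$ act diagonally on $C^n$, and put $Y = C^n/G$ and $D = D'/G$. The action is free, and each component of $D'$ is disjoint from its translates by nontrivial elements. Therefore $Y$ is smooth, and $D$ is an ample divisor with simple normal crossings. The variety $X = Y \smallsetminus D$ is smooth and affine, and
\[
\Delta(D) = (\Sigma_1 * \cdots * \Sigma_n)/G.
\]
The action of $G$ on the join is free, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
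Parts~\eqref{it:main-vanish} and~\eqref{it:main-fixed} follow from Lemma~\ref{lem:positive} and Theorems~\ref{thm:vanishing} and~\ref{thm:fixed}. A discrete amenable group with property~(T) is finite~\cite[Theorem~1.1.6]{bhv}. Every finite group occurs by Proposition~\ref{prop:finite}.
\end{proof}

\begin{cor}\label{cor:threefold}
Let $K$ be a finite connected $2$-complex with amenable fundamental group. The following conditions are equivalent:
\begin{enumerate}
\item The wedge of $K$ with some finite number of $2$-spheres is homotopy equivalent to the boundary complex of an affine threefold.
\item The group $\pi_1(K)$ is finite.
\end{enumerate}
\end{cor}
\begin{proof}
The first condition implies the second by Theorem~\ref{thm:main}. Conversely, suppose that $G = \pi_1(K)$ is finite. Let $\Delta = (\Sigma_1 * \Sigma_2 * \Sigma_3)/G$ be as in Proposition~\ref{prop:finite}, with $|\Sigma_2|, |\Sigma_3| \ge 2$.

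Adding one $G$-orbit to $\Sigma_1$ has the effect of attaching to $\Delta$ the cone on the connected graph $\Sigma_2 * \Sigma_3$. The attaching map factors through the universal cover of $\Delta$, so it is null-homotopic. Up to homotopy, we have therefore added $(|\Sigma_2|-1)(|\Sigma_3|-1)$ copies of $S^2$. It follows that $\Delta \vee \bigvee^c S^2$ is the boundary complex of an affine threefold for arbitrarily large $c$.

By a theorem of Whitehead~\cite{whi}, two finite connected $2$-complexes with isomorphic fundamental groups become homotopy equivalent after finitely many $2$-spheres are added to each. Hence $K \vee \bigvee^a S^2 \simeq \Delta \vee \bigvee^b S^2$ for some $a$ and $b$. Now choose $c \ge b$ as above, and add $c - b$ spheres to both sides.
\end{proof}

\section{An infinite fundamental group in positive characteristic}
\label{sec:charp}

Let $p$ be an odd prime, and let $\bk = \overline{\F}_p$. It is well known that an abelian scheme has finite $\ell$-adic monodromy on the normalization of each component of its supersingular locus. We will apply this to a threefold in which the supersingular locus contains an ample divisor.

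\subsection{Background on Ekedahl--Oort strata}
\label{ss:eo}

Fix an odd prime $\ell \ne p$. Let $\cA$ be the moduli space over $\bk$ of principally polarized abelian fourfolds with full level-$\ell$ structure, and let $\omega$ be the Hodge line bundle on $\cA$, which is ample.

The Ekedahl--Oort strata $S_\varphi \subset \cA$ are indexed by integer sequences $\varphi = (\varphi_1, \ldots, \varphi_4)$ such that $\varphi_i - \varphi_{i-1} \in \{0,1\}$, where $\varphi_0 = 0$. We need the following facts.
\begin{enumerate}
\item Each $S_\varphi$ is nonempty and smooth of pure dimension $\sum \varphi_i$, and its closure is a union of strata. Its points have $p$-rank zero if $\varphi_1 = 0$. See~\cite{oort2, vw}.\label{it:eo-dim}
\item The stratum $S_\varphi$ is contained in the supersingular locus if and only if $\varphi_2 = 0$. See~\cite{co, har}.\label{it:eo-ss}
\item Some positive power of $\omega$ has a section on $\overline{S_\varphi}$ whose nonvanishing locus is exactly $S_\varphi$. See~\cite{box, gk}.\label{it:eo-hasse}
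\item The locus of $p$-rank zero is closed in $\cA$ and projective. A supersingular abelian variety over an algebraically closed extension of $\bk$ is isogenous to a power of an elliptic curve defined over $\bk$. See~\cite{oort1}.\label{it:eo-complete}
\end{enumerate}

Let $\varphi = (0,1,1,1)$. By~\eqref{it:eo-ss}, we may choose a connected component $X$ of $S_\varphi$ that is not contained in the supersingular locus. Let $\oX$ be its closure in $\cA$.

\begin{lem}\label{lem:eo}
The variety $X$ is a smooth affine threefold, and $\oX$ is projective. The complement $\oX \smallsetminus X$ is the support of an effective ample Cartier divisor $H$, and all of its points are supersingular.
\end{lem}
\begin{proof}
By~\eqref{it:eo-dim} and~\eqref{it:eo-complete}, $X$ is smooth of dimension~$3$ and $\oX$ is projective. Since $\oX \cap S_\varphi = X$, the section in~\eqref{it:eo-hasse} defines the divisor $H$. In particular, $X$ is affine.

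Each point of $\oX \smallsetminus X$ belongs to a stratum $S_\psi \subset \overline{S_\varphi} \smallsetminus S_\varphi$. This stratum has dimension at most $2$. If $\psi_2$ were positive, we would have $\psi_2 + \psi_3 + \psi_4 \ge 3$. So $\psi_2 = 0$, and $S_\psi$ is supersingular by~\eqref{it:eo-ss}.
\end{proof}

\subsection{A compactification with ample boundary}

We use resolution of singularities for threefolds~\cite{cp}, in the following form. There is a birational map $Y_0 \to \oX$ from a smooth projective variety that is an isomorphism over $X$, and such that $D_0 = Y_0 \smallsetminus X$ is a divisor with simple normal crossings. Moreover, any ideal sheaf on $Y_0$ that is trivial on $X$ can be made invertible by a sequence of blow-ups with smooth centers lying over $D_0$, at the end of which the complement of $X$ again has simple normal crossings.

The next lemma is a version of a result of Goodman~\cite{goo}.

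\begin{lem}\label{lem:ample}
There is a smooth projective compactification $Y$ of $X$ that maps to $\oX$, and such that $D = Y \smallsetminus X$ has simple normal crossings and is the support of an effective ample divisor.
\end{lem}
\begin{proof}
Let $L$ be an ample divisor on $Y_0$. Since $X$ is affine, $\cO(-L)|_X$ is generated by finitely many sections. For $m \gg 0$, they extend to sections of $\cO(mD_0 - L)$. Their base ideal is trivial on $X$. Let $\psi: Y \to Y_0$ be a sequence of blow-ups as above that makes this ideal invertible. Then $\psi^*(mD_0 - L) - F_1$ is base-point free for some divisor $F_1$ supported on $D$.

There are also an integer $t > 0$ and a divisor $F_2$ supported on $D$ such that $t\psi^*L - F_2$ is ample. It follows that
\[
t\big(\psi^*(mD_0 - L) - F_1\big) + (t\psi^*L - F_2) = tm\,\psi^*D_0 - tF_1 - F_2
\]
is an ample divisor supported on $D$. The pullback of $H$ is nef and effective, with support $D$. Adding a large multiple of it makes all the coefficients positive.
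\end{proof}

\subsection{The monodromy representation}

Let $Y$ and $D$ be as in Lemma~\ref{lem:ample}. The $\ell$-adic Tate module of the universal abelian scheme defines a continuous homomorphism
\[
\rho: \pi_1^{\text{\'et}}(Y) \to \ker\big(\GL_8(\Z_\ell) \to \GL_8(\F_\ell)\big).
\]
The target is torsion-free, because $\ell$ is odd.

\begin{lem}\label{lem:monodromy}
The restriction of $\rho$ to each component $D_i$ is trivial, but the image of $\rho$ is infinite.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:eo}, the abelian variety over the function field $\bk(D_i)$ is supersingular. By fact~\eqref{it:eo-complete} of Section~\ref{ss:eo}, it becomes isogenous to a constant abelian variety over a finite extension. The absolute Galois group of $\bk(D_i)$ therefore has finite image under $\rho$, and this image must be trivial. That Galois group surjects onto $\pi_1^{\text{\'et}}(D_i)$, since $D_i$ is smooth.

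Suppose that the image of $\rho$ is finite, and hence trivial. Choose a closed point $y \in X$ that is not supersingular, and a closed point $y' \in D$. Choose a finite field $\F_q$ over which $Y$, the abelian scheme, and these two points are all defined. The arithmetic fundamental group acts on the Tate module through $\mathrm{Gal}(\bk/\F_q)$. The fibers at $y$ and $y'$ thus have the same characteristic polynomial of Frobenius, and hence the same Newton polygon. This is impossible, since only one of them is supersingular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
Let $Q$ be a continuous finite quotient of the image of $\rho$, and let $Y' \to Y$ be the corresponding connected \'etale cover. The preimage $D'$ of $D$ is the support of an effective ample divisor, so it is connected.

By Lemma~\ref{lem:monodromy}, the cover is trivial over each $D_i$, and hence over each stratum. It follows that $\Delta(D') \to \Delta(D)$ is a connected covering space of degree $|Q|$. Since the image of $\rho$ is an infinite profinite group, $|Q|$ can be made arbitrarily large. We conclude that $\pi_1(\Delta(D))$ is infinite.
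\end{proof}

\begin{rmk}
The divisor $D$ is positive, so Theorems~\ref{thm:vanishing} and~\ref{thm:fixed} apply to it. In particular, a proof that $\Gamma$ is always finite over $\C$ would need some input that is special to characteristic zero.
\end{rmk}

\section{Examples}
\label{sec:examples}

We first check that the estimates above cannot be improved. Let $D \subset \bP^n$ be a union of $N \ge n+1$ hyperplanes in general position. Take $a_i = 1$, $A = D$, and $E = 0$. Every divisor class on a stratum is a real multiple of $A$, so Lemma~\ref{lem:hodge} is an equality. Therefore
\[
\|d^*\alpha\| = \|\alpha\|
\]
for every cocycle $\alpha$ of degree $1 \le k \le n-2$. The complex $\Delta(D)$ is the $(n-1)$-skeleton of a simplex with $N$ vertices. It has nonzero cohomology in degree $n-1$, so the range of degrees in Theorem~\ref{thm:vanishing} is also sharp.

Next, consider Higman's group~\cite{hig}
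\[
G = \la x_i \ (i \in \Z/4) \mid x_i^{-1} x_{i+1} x_i = x_{i+1}^2 \ra.
\]
Its presentation complex is acyclic, so it satisfies~\eqref{eqn:rational} for every $n$. The group $G$ has no nontrivial finite quotient, and hence no nontrivial finite-dimensional representation. Thus neither finite covers nor local systems of finite rank give any obstruction. By~\cite{kk}, $G$ is the fundamental group of the resolution complex of a rational singularity. However, $G$ is a nontrivial amalgamated product, so it does not have property~(T); see~\cite[\S2.3]{bhv}. It is also not free, so it is not the fundamental group of a graph. We conclude that $G$ does not arise from an affine variety of any dimension.

Finally, the group $\mathrm{SL}_3(\Z)$ has property~(T), but its image in $\GL_3(\C)$ is unbounded. By Theorem~\ref{thm:fixed}, it does not arise from an affine variety either. Property~(T) is therefore necessary in dimension at least three, but it is not sufficient.

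\end{document}
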